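\documentclass[twoside,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newtheorem{lem}{LEMMA}[section]
\newtheorem{theo}[lem]{THEOREM}
\newtheorem*{lemA}{LEMMA A.1}
\newtheorem*{lemB}{LEMMA B.1}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\B{{\mathcal B}}
\newcommand\cD{{\mathcal D}}
\newcommand\cP{{\mathcal P}}
\newcommand\cR{{\mathcal R}}
\newcommand\sA{{\mathsf A}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand\bit[1]{\textsf{\textsl{#1}}}

\begin{document}

\title{\bf Saddle-Foci and Infinitely Many Attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every closed manifold of dimension three or more carries an open set of vector
fields, each of which has infinitely many attracting periodic orbits. Thus
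Palis' finiteness conjecture fails for flows already in dimension three, where
the example is open in the $C^r$ topology for every $r>1$. The cause is an
attracting cycle of the period doubling operator near a saddle-focus.
\end{abstract}

\section{Introduction.}

Sheldon Newhouse found open sets of diffeomorphisms in which a residual subset
has infinitely many sinks. (See \cite{N1}.) Jacob Palis conjectured that such
behavior can always be removed by a small perturbation: for each $r\ge1$, a
$C^r$-dense set of flows, and of diffeomorphisms, of a closed manifold should
have only finitely many attractors, with basins filling a set of full measure
\cite{P}. This is a basic question about attractors in the measure theoretic
sense of Milnor \cite{M}. The cylinder maps of Kan \cite{K} and of Bonifant and
Milnor \cite{BM} show how strangely such attractors can behave. However, those
examples depend on keeping two boundary circles invariant, so they do not tell
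us what can survive \emph{all} small perturbations on a closed manifold. This
note will prove the following.

\begin{theo}\label{main}
Let $M$ be a closed manifold of dimension $d\ge3$, and let $r\ge2$. If $d=3$,
any real $r>1$ is allowed. There is a $C^\infty$ vector field on $M$ with a
$C^r$-neighborhood in which {\bf every} vector field has a hyperbolic
equilibrium $o$ with the following properties.
\begin{enumerate}
\item[\bf 1.] There are infinitely many hyperbolic attracting periodic orbits,
and they accumulate at $o$.
\item[\bf 2.] The unstable manifold of $o$ accumulates at a point of
$W^s(o)\smallsetminus\{o\}$, but there is no orbit homoclinic to $o$.
\item[\bf 3.] The likely limit set, that is the smallest closed set containing
the $\omega$-limit set of almost every point, is not Lyapunov stable.
\end{enumerate}
\end{theo}

Each of these periodic orbits has an open basin, so no finite collection of
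attractors, or of asymptotic measures, can account for almost every orbit. Thus
the first statement disproves the conjecture for flows, including smooth and real
analytic flows. The dimension cannot be lowered for orientable manifolds, by
Peixoto's theorem \cite{Pe}. The second statement shows that Hayashi's $C^1$
connecting lemma \cite{Hay} is false in the $C^r$ topology for every $r>1$. The
third answers, for flows, a question recorded for diffeomorphisms by Shilin
\cite{Sh}, who proved that such instability is locally generic.

The earlier results on infinitely many sinks hold for dense or residual sets of
systems, or of families. Ovsyannikov and Shilnikov \cite{OS} found them
densely among suitable flows with a loop to a saddle-focus. Berger \cite{B} found
them at every parameter of a locally generic family of maps; see \cite{MT} for
recent developments. In the opposite direction, Gorodetski and Kaloshin \cite{GK}
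showed that, near a homoclinic tangency, sinks of bounded complexity are almost
surely finite in number. None of these results decides whether the systems with
infinitely many sinks can contain an open set.

The proof uses period doubling renormalization, in the sense of Feigenbaum
\cite{F} and of Coullet and Tresser \cite{CT}. For unimodal maps, and for the
Lorenz maps studied in \cite{MW}, renormalization has expanding directions, so a
small perturbation ends the cascade. Near a saddle-focus the return map involves
a complex exponent which renormalization does not change. We will choose this
exponent so that \emph{no expanding direction is left}. The cascade then cannot
be stopped, and every second stage contributes a sink. The idea of using such
moduli as control parameters is due to Gonchenko, Shilnikov, Sten'kin and Turaev
\cite{GSST}. (Compare \cite{GTGN} for the resulting degeneracies of multi-circuit
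loops, and \cite{HKN} for cascades of homoclinic doublings in two-parameter
families.)

Section \ref{cycle} will construct the attracting cycle for a one-dimensional
model. Section \ref{pert} will show that it controls all nearby two-dimensional
return maps, and \S\ref{sinks} will prove Theorem \ref{main}. Two appendices
supply a linearization lemma and the spectral computation.

\section{Preliminaries.}\label{prelim}

Let $\mu=\nu+i\omega$ with $\nu,\omega>0$, and consider the linear
\bit{saddle-focus}
\begin{equation}\label{lin}
\dot x=x\,,\qquad \dot z=-\mu z\,,\qquad (x,z)\in\R\times\C\,,
\end{equation}
on the box $V=\{|x|\le2,\ |z|\le3\}$. We use two cross-sections,
$$\Sigma^-=\{(x,e^q)\;;\ x,q\in[-1,1]\}\qquad{\rm and}\qquad
\Sigma^+=\{(1,z)\;;\ |z|\le3\}\,,$$
with coordinates $(x,q)$ and $z$ respectively. The line $x=0$ of $\Sigma^-$ lies
in the stable manifold, and the point $z=0$ of $\Sigma^+$ lies on the \bit{upper
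separatrix}. If $x>0$, the orbit through $(x,q)\in\Sigma^-$ reaches $\Sigma^+$
after time $-\log x$, at the point
$$\Psi_\mu(x,q)=e^qx^\mu\,.$$
This formula survives perturbation, by the following form of Hartman's theorem.

\begin{lemA}
For each $0<\alpha\le1$ there is a $\beta>0$ with the following property. Suppose
that $2/3\le\nu\le1$ and $\eta>0$. If $X$ is sufficiently $C^{1+\alpha}$-close to
$(\ref{lin})$ on a fixed neighborhood of $V$, then there are an exponent $\mu'$
with $|\mu'-\mu|<\eta$, and an embedding of $V$ which is $\eta$-close to the
inclusion in $C^{1+\beta}$, carrying the oriented orbits of the linear
saddle-focus with exponent $\mu'$ to those of $X$.
\end{lemA}

\noindent See Appendix A for the proof. We fix $\alpha$ and $\beta$ from now on.

A \bit{transition map} will mean a $C^1$ map $T$, from a disk around $0$ in
$\Sigma^+$ to $\Sigma^-$, which moves each point along its forward orbit for a
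continuously varying positive time. If $T$ is a transition map, then so is
$T\circ\Psi_\mu\circ T$ on any such disk where it is defined. A fixed point of
$T\circ\Psi_\mu$ lies on a periodic orbit. If both of its eigenvalues are inside
the unit circle, then this orbit is hyperbolic and attracting, or briefly a
\bit{sink}.

If the second component of $T$ is constant, and the first depends only on one
real linear function of $z$, then $T\circ\Psi_\mu$ reduces to a map of the form
$x\mapsto G\big(\Re(Ax^\mu)\big)$. Our example will lie close to the following
special one. Let $\gamma=(\sqrt5-1)/2$, so that $\gamma^2+\gamma=1$, and put
$$\omega_*=\gamma^{5/2}\,,\qquad \mu_*=1+i\omega_*\,,\qquad
A_*=-1-i\gamma^{-1/2}\,.$$
Note that $|A_*|=1/\gamma$.

\begin{lem}\label{modelsink}
The map $x\mapsto1+\Re(A_*x^{\mu_*})$ has a fixed point $x_*>0$ with multiplier
in $(0,1)$.
\end{lem}

\noindent{\bf Proof.} Let $x=e^t$ and $h(t)=\Re(A_*e^{i\omega_*t})$. The fixed
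points are the solutions of $h(t)=1-e^{-t}$, and the multiplier is $h(t)+h'(t)$.
Since $h$ has amplitude $1/\gamma>1$, there is one point in each period where
$$h=1\qquad{\rm and}\qquad h'=-\omega_*\sqrt{\gamma^{-2}-1}=-\gamma^2\,.$$
For large $t$ there is a solution near each such point, and its multiplier tends
to $1-\gamma^2=\gamma$.\qed\medskip

Fix $R\ge4$ with $R>|A_*|x_*+1$. Let $\B$ be the real Banach space of bounded
holomorphic functions on the disk $|u|<2R$ which are real on the real axis, with
the supremum norm. The index $j$ will take the values $1,2$, and is read modulo
two. Given $\mu$, together with $A_j\in\C$ and real numbers $s_j>0$ and
$\Lambda_j\neq0$, put
$$\varphi_j(x)=\Re(A_jx^\mu)\,,\qquad \sigma_j=s_j/\Lambda_j\,,$$
and define the \bit{doubling operators}
$$(\cR_jG)(u)=\frac1{s_j}\,G\Big(\varphi_j\big(G(\sigma_ju)\big)\Big)\,.$$
Here $\varphi_j$ is extended holomorphically to a neighborhood of $x=1$. We only
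consider data with $(\mu,A_1,A_2,\Lambda_1,\Lambda_2)$ near
$(\mu_*,A_*,-1,-\gamma,-1)$, with $s_j$ small, and with $G$ near the function
$1+u$. In particular $\varphi_j(1)$ is near $-1$. There is then a fixed small
$v_0>0$ such that $G\circ\varphi_j\circ G$ is holomorphic and uniformly bounded on
$|v|\le2v_0$, the outer $G$ being evaluated only in $|u|<2$. Hence $\cR_j$ is an
analytic map from a neighborhood of $1+u$ into $\B$.\medskip

\noindent{\bf Definition.} Such data, together with two functions $G_j\in\B$,
form a \bit{doubling cycle} if the maps $g_j=G_j\circ\varphi_j$ satisfy
\begin{equation}\label{c1}
G_j(0)=G_j'(0)=1\,,\qquad g_j(1)=s_j\,,\qquad g_j'(1)=\Lambda_j\,,\qquad
\cR_jG_j=G_{j+1}\,,
\end{equation}
and if
\begin{equation}\label{c2}
\sigma_jA_{j+1}=s_j^{\,\mu}A_j\,.
\end{equation}
These conditions imply that $g_{j+1}(x)=g_j\circ g_j(s_jx)/s_j$ for small $x>0$.
Let $\cD_j$ be the derivative of $\cR_j$ at $G_j$. The cycle is \bit{attracting}
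if $\cD_2\cD_1$ has spectral radius less than one.

\section{An Attracting Cycle.}\label{cycle}

\begin{theo}\label{thcycle}
For every large integer $n$ there is an attracting doubling cycle, with $\nu<1$,
such that as $n\to\infty$
$$s_j\to0\,,\qquad G_j\to1+u\,,\qquad
(\mu,A_1,A_2,\Lambda_1,\Lambda_2)\to(\mu_*,A_*,-1,-\gamma,-1)\,.$$
\end{theo}

\noindent{\bf Outline of the Proof.}
\begin{itemize}
\item Rescaling by a small factor makes $G$ nearly affine. So the main danger of
expansion comes from the value $G(0)$ and the slope $G'(0)$.
\item The fourth return of the separatrix is magnified by $1/(s_1s_2)$. We arrange
that this return, as a function of the value and the slope, has very nearly a
critical point at $G_1$. This imposes two real conditions.
\item The quadratic term of $G$ is small, but it is magnified as well, and cannot
be ignored. It turns out to act almost exactly like a change of slope, so it
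imposes no third condition.
\item The two conditions are met by varying the two real parameters in $\mu$.
Together with (\ref{c2}) they form six equations in six unknowns, which have a
nondegenerate solution in the limit.
\end{itemize}

We first solve (\ref{c1}), ignoring (\ref{c2}).

\begin{lem}\label{family}
For $(s_1,s_2,\Lambda_1,\Lambda_2,\mu)$ near $(0,0,-\gamma,-1,\mu_*)$, the
equations $(\ref{c1})$ have a solution $(A_j,G_j)$ which depends continuously on
these parameters, with
$$\|G_{j+1}-(1+u)\|=O(s_j)\,.$$
As $s_1,s_2\to0$, the number $A_j$ tends uniformly to the solution of
$\Re A_j=-1$, $\Re(\mu A_j)=\Lambda_j$.
\end{lem}

\noindent{\bf Proof.} Write $G_j=1+u+W_j$, where $W_j\in\B$ vanishes to second
order at $0$. By Taylor's formula, (\ref{c1}) is equivalent to the equations
$g_j(1)=s_j$ and $g_j'(1)=\Lambda_j$ together with
$$W_{j+1}(u)=\frac{\sigma_j}{\Lambda_j}\,u^2\int_0^1(1-t)\,
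(g_j\circ G_j)''(t\sigma_ju)\,dt\,.$$
These equations make sense, and are smooth in all variables, for $s_j$ in a full
neighborhood of zero. At $s_1=s_2=0$ they say that $W_j=0$, that $\Re A_j=-1$,
and that $\Re(\mu A_j)=\Lambda_j$. Their derivative with respect to the unknowns
$(W_j,A_j)$ is triangular there, and is invertible since $\omega\ne0$. Now apply
the Implicit Function Theorem.\qed\medskip

Next introduce six real parameters $(L,\omega,\xi,\rho,\theta_1,\theta_2)$, and set
\begin{gather*}
\log s_1=\frac{\theta_1-2\pi n}{\omega}\,,\qquad
\log s_2=\frac{\theta_2-2\pi n^2}{\omega}\,,\qquad
\nu=1+\frac{\rho}{\log s_2}\,,\\
\Lambda_1=-L\,,\qquad\Lambda_2=-1+\xi s_1\,.
\end{gather*}
The parameters range over a small closed ball $\cP$, independent of $n$, centered
at the point
\begin{equation}\label{center}
L=\gamma\,,\quad\omega=\omega_*\,,\quad\xi=-2\,,\quad\rho=\log(1/\gamma)\,,\quad
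\theta_1=-\arg A_*\,,\quad\theta_2=\arg A_*\,.
\end{equation}
For large $n$, Lemma \ref{family} provides $A_j$ and $G_j$, and hence $\cD_j$, at
every point of $\cP$. Note that $\nu<1$. As $n\to\infty$, the following hold
uniformly on $\cP$:
\begin{gather*}
s_2/s_1^{\,m}\to0\ \ \text{for every }m\,,\qquad \nu\to1\,,\qquad
s_1^{\,\mu-1}\to e^{i\theta_1}\,,\qquad s_2^{\,\mu-1}=e^{\rho+i\theta_2}\,,\\
A_1\to A(L,\omega):=-1-i\,\frac{1-L}{\omega}\,,\qquad A_2\to-1\,.
\end{gather*}
The key computation, which is carried out in Appendix B, can be stated as follows.

\begin{lemB}
For large $n$ there are continuous real functions $I_1$ and $I_2$ on $\cP$, which
converge uniformly as $n\to\infty$ to
$$\xi+2\qquad{\rm and}\qquad J=\frac{\omega^2-(2L-1)(1-L)}{L}$$
respectively, such that $\cD_2\cD_1$ has spectral radius less than one at every
common zero of $I_1$ and $I_2$.
\end{lemB}

\noindent{\bf Proof of Theorem \ref{thcycle} (conclusion).} Condition (\ref{c2})
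says that $A_{j+1}=\Lambda_js_j^{\,\mu-1}A_j$. So we must find a zero of the
continuous map
$$\big(A_2-\Lambda_1s_1^{\,\mu-1}A_1\,,\ \ A_1-\Lambda_2s_2^{\,\mu-1}A_2\,,\ \ I_1\,,
\ \ I_2\big)$$
from $\cP$ to $\C^2\times\R^2$. This map converges uniformly to
$$\big(Le^{i\theta_1}A(L,\omega)-1\,,\ \ A(L,\omega)-e^{\rho+i\theta_2}\,,\ \ \xi+2\,,
\ \ J\big)\,.$$
We claim that (\ref{center}) is a nondegenerate zero of the limit. The second and
third components, and the argument of $Le^{i\theta_1}A(L,\omega)$, determine
$\rho,\theta_2,\xi,\theta_1$ nondegenerately in terms of $(L,\omega)$. There remain
the equations $L\,|A(L,\omega)|=1$ and $J=0$. Both have nonzero derivative in
$\omega$, and they define the curves
$$\omega^2=\frac{L^2(1-L)}{1+L}\qquad{\rm and}\qquad\omega^2=(2L-1)(1-L)\,.$$
The difference between the two right hand sides is $(1-L)(1-L-L^2)/(1+L)$, which
has a simple zero at $L=\gamma$. There $\omega^2=\gamma^5$ and $A(L,\omega)=A_*$.
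This proves the claim.

The limit map therefore has degree $\pm1$ on every small ball around
(\ref{center}). Hence for large $n$ the actual map has a zero, and these zeros can
be chosen to converge to (\ref{center}).\qed

\section{Perturbations.}\label{pert}

Fix a cycle given by Theorem \ref{thcycle}, with $n$ large. Choose $\kappa_0<1$ so
that $\kappa_0^2$ exceeds the spectral radius of $\cD_2\cD_1$. The formula
$$\|h\|_j=\|h\|+\sum_{m\ge1}\kappa_0^{-m}\,\|\cD_{j+m-1}\cdots\cD_j\,h\|$$
defines an equivalent norm on $\B$, with $\|\cD_jh\|_{j+1}\le\kappa_0\|h\|_j$. So
there is a $\kappa<1$ such that
\begin{equation}\label{contr}
\|\cR_jH-G_{j+1}\|_{j+1}\le\kappa\,\|H-G_j\|_j\qquad
\text{for all $H$ near $G_j$}\,.
\end{equation}

A real return map differs from the model in three ways: it is two-dimensional, it
is not analytic, and its exponent is slightly wrong. We will see that these errors
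act as a small bounded forcing term in (\ref{contr}).

Let $\Delta=\{|z|\le R\}\subset\C$. Write $[f]$ for the $\beta$-H\"older seminorm of
the derivative $Df$, and $|f|_{1+\beta}=\sup|f|+\sup|Df|+[f]$. Let $\delta>0$ be
small, and let $\mu'=\nu'+i\omega'$ satisfy $|\mu'-\mu|\le\delta^3$. Consider a
$C^{1+\beta}$ map $T=(P,Q)$ from a disk around $0$ in $\Sigma^+$ to $\Sigma^-$.
\medskip

\noindent{\bf Definition.} A \bit{frame of type $j$} for $T$ is a pair of numbers
$S>0$ and $Z\in\C$, with
\begin{equation}\label{frame}
ZA_j=e^{Q(0)}S^{\mu'}\,,
\end{equation}
such that $T$ is defined on $Z\Delta$. In the rescaled coordinates $x/S$,
$q-Q(0)$ and $z/Z$, the map $\Psi_{\mu'}$ becomes
$\widehat\Psi(x,q)=A_je^qx^{\mu'}$, and $T$ becomes the map $\widehat T$ on
$\Delta$ with components
$$\widehat P(z)=P(Zz)/S\,,\qquad\widehat Q(z)=Q(Zz)-Q(0)\,.$$
We say that $T$ is \bit{good} in this frame if $\widehat P(z)=H(\Re z)+E(z)$, where
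$H\in\B$ and
$$\|H-G_j\|_j\le\delta\,,\qquad E(0)=0\,,\quad DE(0)=0\,,\quad[E]\le\delta^2\,,
\qquad|\widehat Q|_{1+\beta}\le\delta^3\,.$$

\begin{lem}\label{step}
Suppose that $n$ is large, and that $\delta$ is small depending on $n$. Let $T$ be
good in a frame $(S,Z)$ of type $j$, with $S\le1/2$. Then
$T_+=T\circ\Psi_{\mu'}\circ T$ is good in a frame $(S_+,Z_+)$ of type $j+1$, and
$$S_+\le S/2\,,\qquad|Q_+(0)-Q(0)|\le|\widehat Q|_{1+\beta}\,,\qquad
|\widehat Q_+|_{1+\beta}\le\tfrac12|\widehat Q|_{1+\beta}\,.$$
\end{lem}

\noindent{\bf Proof.} Constants called $C_0$ are independent of both $n$ and
$\delta$, while constants called $C$ may depend on $n$. On the disk $|v|\le v_0$
the function $\widehat P$ is close to $1$, so that $\widehat\Psi\circ\widehat T$ is
defined, takes values in $\Delta$, and is bounded in $C^{1+\beta}$ by $C_0$. In the
old frame, $T_+$ is therefore defined on this disk, with components
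$$\Gamma=\widehat P\circ\widehat\Psi\circ\widehat T\qquad{\rm and}\qquad
\Theta=\widehat Q\circ\widehat\Psi\circ\widehat T\,.$$
Compare $\Gamma$ with the smooth function $\Gamma_0(v)=H(\varphi_j(H(\Re v)))$, which
is what we would get if $E$ and $\widehat Q$ were zero and $\mu'$ were $\mu$. Since
$H$ and $\widehat\Psi$ are uniformly bounded in $C^3$ on the sets involved, the
chain rule gives
\begin{equation}\label{err}
|\Gamma-\Gamma_0|_{1+\beta}\le C_0\delta^2\,,\qquad
|\Theta|_{1+\beta}\le C_0|\widehat Q|_{1+\beta}\,.
\end{equation}
Also $Q_+(0)-Q(0)=\Theta(0)$ is a value of $\widehat Q$, which proves the second
inequality of the lemma.

\emph{The new frame.} We have $D\Gamma(0)=a\,D\widehat P(0)+a'D\widehat Q(0)$,
where $a$ is close to $\Lambda_j$ and $a'$ is bounded. Since $D\widehat P(0)$ is
the form $v\mapsto H'(0)\Re v$, it follows that $D\Gamma(0)$ is a nonzero real
multiple of $v\mapsto\Re(e^{-i\vartheta}v)$ for some $|\vartheta|\le C\delta^3$.
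Define $s_+>0$ and $\sigma_+\in\C$ by
$$\omega'\log s_+=\omega\log s_j+\vartheta\,,\qquad
\sigma_+=\sigma_j\,e^{\Theta(0)}\,s_+^{\,\mu'}/s_j^{\,\mu}\,.$$
Then $\sigma_+$ is a real multiple of $e^{i\vartheta}$, and
\begin{equation}\label{close}
|s_+-s_j|+|\sigma_+-\sigma_j|\le C\delta^3\,.
\end{equation}
Put $S_+=s_+S$ and $Z_+=\sigma_+Z$. It follows from (\ref{c2}) and (\ref{frame})
that $Z_+A_{j+1}=e^{Q_+(0)}S_+^{\,\mu'}$. For large $n$ we have $s_+\le1/2$ and
$|\sigma_+|R\le v_0$. So this is a frame of type $j+1$, in which
$$\widehat P_+(z)=\Gamma(\sigma_+z)/s_+\,,\qquad
\widehat Q_+(z)=\Theta(\sigma_+z)-\Theta(0)\,.$$
Since $|\sigma_+|\le C_0s_j$, we get
$|\widehat Q_+|_{1+\beta}\le C_0s_j|\widehat Q|_{1+\beta}$. This proves the third
inequality for large $n$.

\emph{The new splitting.} Consider the difference
$$F(z)=\widehat P_+(z)-(\cR_jH)(\Re z)=\frac{(\Gamma-\Gamma_0)(\sigma_+z)}{s_+}
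+\left(\frac{\Gamma_0(\sigma_+z)}{s_+}-\frac{\Gamma_0(\sigma_jz)}{s_j}\right).$$
By (\ref{close}) the term in parentheses has $C^{1+\beta}$ norm at most
$C\delta^3$. By (\ref{err}) the other term has $C^1$ norm at most $C\delta^2$,
while its seminorm is at most $C_0|\sigma_+|^{1+\beta}\delta^2/s_+$. Thus
$$|F(0)|+|DF(0)|\le C\delta^2\,,\qquad[F]\le C_0s_j^{\,\beta}\delta^2+C\delta^3\,.$$
By the choice of $\vartheta$, the affine part of $F$ at $0$ depends only on
$\Re z$. Add this affine part to $\cR_jH$ to obtain $H_+\in\B$, and let $E_+$ be
the rest of $F$. Using (\ref{contr}), we find that
$$\|H_+-G_{j+1}\|_{j+1}\le\kappa\delta+C\delta^2\,,\qquad
[E_+]\le C_0s_j^{\,\beta}\delta^2+C\delta^3\,.$$
First choose $n$ so large that $C_0s_j^{\,\beta}\le1/2$. For small $\delta$ the two
right hand sides are then at most $\delta$ and $\delta^2$.\qed

\begin{lem}\label{sink}
Suppose that $n$ is large, and that $\delta$ is small depending on $n$. If $T$ is
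good in a frame of type $1$, with $S(x_*+1)\le1/2$ and $|Q(0)|\le1/2$, then
$T\circ\Psi_{\mu'}$ has a fixed point with $0<x<S(x_*+1)$, whose eigenvalues both
lie inside the unit circle.
\end{lem}

\noindent{\bf Proof.} By the choice of $R$, the map $\widehat T\circ\widehat\Psi$
is defined on a fixed neighborhood of $(x_*,0)$. There it is as $C^1$-close as we
please to
$$(x,q)\mapsto\big(1+e^q\Re(A_*x^{\mu_*})\,,\ 0\big)\,.$$
By Lemma \ref{modelsink}, this last map has a hyperbolic attracting fixed point at
$(x_*,0)$, and such a point persists.\qed

\section{Infinitely Many Sinks.}\label{sinks}

{\bf Proof of Theorem \ref{main}.} First suppose that $d=3$, and take
$\alpha=\min(r-1,1)$. Fix $n$, and then $\delta$, as in \S\ref{pert}, with
$(R+1)\delta<1$.\medskip

\emph{The unperturbed field.} Let $S_0>0$ be very small, put
$Z_0=S_0^{\,\mu}/A_1$, and define
$$T^0(Z_0z)=\big(S_0\,G_1(\Re z)\,,\ \pm\delta^4\Im z\big)\qquad
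{\rm for}\quad|z|\le R+1\,.$$
Since $G_1$ is close to $1+u$, this is a smooth embedding of a small disk of
$\Sigma^+$ into $\Sigma^-$.

Let $X^0$ be the field (\ref{lin}) near $V$. Push the domain of $T^0$ forward along
the flow to the face $x=2$ of $V$, and push its image backward to the face
$|z|=3$. Join the two resulting disks by a tube outside of $V$, and extend $X^0$ so
that it flows through this tube. Any two equally oriented embeddings of a closed
disk in the plane are isotopic. Hence, for one choice of the sign $\pm$, the flow
in the tube can be chosen so that the resulting transition map is exactly $T^0$.
Let the lower separatrix run through a second tube to a hyperbolic attracting
equilibrium. Finally extend $X^0$ to a smooth field of compact support in $\R^3$,
and transplant it to $M$ by a chart.\medskip

\emph{Nearby fields.} Let $X$ be $C^r$-close to $X^0$. Use Lemma A.1 to transport
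$V$ and its two cross-sections, and let $o$ be the image of the origin. The passage
near $o$ is then given exactly by $\Psi_{\mu'}$, with $|\mu'-\mu|\le\delta^3$. The
flow through the tube defines a transition map $T_0=(P_0,Q_0)$. Since $X^0$ is
smooth, and the chart is $C^{1+\beta}$-close to the inclusion, $T_0$ is
$C^{1+\beta}$-close to $T^0$.

The derivative of $z\mapsto P_0(Z_0z)$ at $0$ is a real multiple of
$\Re(e^{-i\vartheta}z)$ for some small $\vartheta$. Define $S$ by
$\omega'\log S=\omega\log S_0+\vartheta$, and define $Z$ by (\ref{frame}) with
$j=1$. Then $Z/Z_0$ is close to $1$ and has argument $\vartheta$. So $\widehat P_0$
is $C^{1+\beta}$-close to $G_1(\Re z)$, and its affine part depends only on
$\Re z$. Also $\widehat Q_0$ is close to $\pm\delta^4\Im z$, whose norm is
$(R+1)\delta^4<\delta^3$. Absorbing the affine part of the difference into $H$, we
see that $T_0$ is good in a frame of type $1$, for every $X$ in some
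$C^r$-neighborhood of $X^0$.

Now apply Lemma \ref{step} indefinitely. We obtain transition maps
$$T_{k+1}=T_k\circ\Psi_{\mu'}\circ T_k\,,$$
which are good in frames of alternating type, with scales $S^{(k)}\le2^{-k}S$. The
numbers $Q_k(0)$ converge, and all lie within $2\delta^3$ of $Q_0(0)$.\medskip

{\bf 1.} By Lemma \ref{sink}, for every even $k$ there is a sink of $X$ which
crosses $\Sigma^-$ at a point with $0<x<S^{(k)}(x_*+1)$. Any one periodic orbit is
compact and disjoint from $W^s(o)$, so it stays away from the line $x=0$ of
$\Sigma^-$. Hence infinitely many of these sinks are distinct. They pass
arbitrarily close to $W^s(o)$, and hence to $o$.\smallskip

{\bf 2.} The points $T_k(0)$ lie on the upper separatrix. Their $x$-coordinates are
positive and tend to zero, so they converge to a point of $W^s(o)\cap\Sigma^-$, and
infinitely many of them are distinct. Thus this separatrix crosses $\Sigma^-$ at
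arbitrarily large times, and cannot converge to $o$. The lower separatrix still
converges to an attracting equilibrium. So there is no homoclinic
orbit.\smallskip

{\bf 3.} (Compare \cite{Sh}.) The likely limit set is closed and contains every
sink, so it contains $o$. A point $p$ of the lower separatrix has a neighborhood
which meets no $\omega$-limit set, since it lies in the basin of an attracting
equilibrium different from $p$. So $p$ is not in the likely limit set. But orbits
which start arbitrarily close to $o$ pass through $p$.\medskip

\emph{Higher dimensions.} For $d>3$, take the field $X^0$ constructed above on the
sphere $S^3$, with $r=2$. Embed $S^3\times\R^{d-3}$ in a chart of $M$, and near
$S^3\times\{0\}$ use the field $(X^0,-Ky)$. For large $K$ this sphere is
$2$-normally hyperbolic and attracting. By \cite[Theorem 4.1]{HPS}, every
$C^2$-close field has a normally attracting invariant sphere, which is the graph of
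a $C^2$-small function over $S^3$. The field induced on $S^3$ by projection is
$C^2$-close to $X^0$, so the argument above applies to it. Its sinks and its
attracting equilibrium remain attracting in $M$, and the unstable manifold of $o$
lies in the invariant sphere. All three statements follow as before.\qed

\begin{rem}
Only the restriction of the field to a compact subset of $\R^3$ was used, and there
$X^0$ can be $C^2$-approximated by polynomials. Thus, for some $N$, \emph{the
polynomial vector fields of degree at most $N$ on $\R^3$ which have infinitely many
attracting limit cycles in a fixed ball contain a nonempty open set of
coefficients.} In particular, the phenomenon has positive Lebesgue measure in a
finite dimensional algebraic family.
\end{rem}

\begin{rem}
The proof gives no explicit value for $n$, and the open set is surely very small.
The inequality $r>1$ enters through the factor $s_j^{\,\beta}$ in Lemma \ref{step},
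and the equilibrium enters through the exponent $\mu$. The argument therefore says
nothing about the conjecture in the $C^1$ topology, or about diffeomorphisms.
\end{rem}

\appendix
\renewcommand{\theequation}{A\arabic{equation}}
\setcounter{equation}{0}
\section*{Appendix A: Linearization.}

The $C^1$ linearization of such an equilibrium is due to Hartman \cite{Har}, and a
H\"older version is due to Newhouse \cite{N2}. Here is a proof of the uniform
statement given in \S\ref{prelim}.\medskip

\noindent{\bf Proof of Lemma A.1.} After an affine change of coordinates close to
the identity, and a constant change of time, $X$ is the sum of a linear saddle-focus
with exponent $\mu'$ and a field $Y$ with $Y(0)=0$ and $DY(0)=0$. Multiply $Y$ by a
fixed cutoff function, equal to one on a box $V_1$ slightly larger than $V$. Then
$Y$ has compact support, and its $C^{1+\alpha}$ norm $\varepsilon$ is small. Let
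$\Phi^t$ be the resulting flow on $\R^3$.

It suffices to find functions, $O(\varepsilon)$-close to $x$ and to $z$ in
$C^{1+\beta}(V_1)$, which are multiplied by $e^t$ and $e^{-\mu't}$ under $\Phi^t$.
Reversing time exchanges the two problems. So call the coordinates $(u,v)$, where
the linear flow acts on $u$ by a similarity $e^{t\sA}$ of ratio $e^{at}$, and on $v$
by a similarity of ratio $e^{-bt}$, with $a,b\in[1/2,2]$. We look for a map $F$,
close to the projection $\pi(u,v)=u$, with $F\circ\Phi^t=e^{t\sA}F$.

We will use the following remark twice. Let $F_t$, for $t\ge0$, be maps on a compact
convex set. Suppose that, for $0\le\tau\le1$, the increment $F_{t+\tau}-F_t$ is
$O(\varepsilon e^{-ct})$ in $C^1$ and $O(\varepsilon e^{Kt})$ in $C^{1+\alpha}$, with
$c>0$. By interpolation between H\"older norms, $F_t$ then converges in
$C^{1+\alpha'}$ for some $0<\alpha'<\alpha$ depending only on $c,K,\alpha$. The
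limit differs from $F_0$ by $O(\varepsilon)$. In both applications the second bound
follows from the chain rule, with an absolute constant $K$, so only the first needs
checking.\smallskip

{\bf Step 1.} The graph transform of $\Phi^1$ preserves the class of graphs $v=k(u)$
through the origin for which $Dk$ has $C^\alpha$ norm at most $C\varepsilon$. So the
unstable manifold is such a graph. Replace $v$ by $v-k(u)$. Then $\{v=0\}$ is
invariant, and for $|\tau|\le1$ the derivative $D\Phi^\tau$ still differs from that
of the linear flow by $O(\varepsilon)$ in $C^\alpha(\R^3)$.\smallskip

{\bf Step 2.} Let $\Phi_0^t$ be the restriction of the flow to $\{v=0\}$, and put
$F_t=e^{t\sA}\Phi_0^{-t}$. Then
$$F_{t+\tau}-F_t=e^{t\sA}\,d_\tau\circ\Phi_0^{-t}\,,\qquad{\rm where}\qquad
d_\tau=e^{\tau\sA}\Phi_0^{-\tau}-{\rm id}\,.$$
Here $d_\tau(0)=0$ and $|Dd_\tau(u)|\le C\varepsilon|u|^\alpha$, while
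$|D\Phi_0^{-t}|\le Ce^{-(a-C\varepsilon)t}$. So on any fixed ball the increments are
$O(\varepsilon e^{-\alpha t/4})$ in $C^1$. The limit $F^u$ satisfies
$F^u\circ\Phi_0^t=e^{t\sA}F^u$, and $DF^u-{\rm id}$ is $O(\varepsilon)$ in
$C^{\alpha'}$ on the ball. This last bound holds on the whole $u$-space. In fact the
flow is linear outside a fixed ball, so that $F^u(u)=e^{t\sA}F^u(e^{-t\sA}u)$ as long
as $e^{-t\sA}u$ has not entered this ball, and $e^{t\sA}$ is an expanding
similarity.\smallskip

{\bf Step 3.} Now put $F_t=e^{-t\sA}F^u\circ\pi\circ\Phi^t$. Then
$$F_{t+\tau}-F_t=e^{-t\sA}\,d_\tau\circ\Phi^t\,,\qquad{\rm where}\qquad
d_\tau=e^{-\tau\sA}F^u\circ\pi\circ\Phi^\tau-F^u\circ\pi\,.$$
This $d_\tau$ vanishes on $\{v=0\}$, and its derivative is $O(\varepsilon)$ in
$C^{\alpha'}(\R^3)$. Hence
\begin{equation}\label{A1}
|d_\tau|\le C\varepsilon|v|\,,\qquad|\partial_ud_\tau|\le C\varepsilon|v|^{\alpha'}\,,
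\qquad|\partial_vd_\tau|\le C\varepsilon\,.
\end{equation}
Let $v_t$ be the $v$-component of $\Phi^t$. For the same reason
$|\partial_uv_1|\le C\varepsilon|v|^{\alpha'}$, while $|\partial_vv_1|\le e^{-1/4}$.
On $V_1$ we therefore have $|v_t|\le Ce^{-t/4}$ and
$|D\Phi^t|\le Ce^{(a+C\varepsilon)t}$, and so
$$|Dv_{t+1}|\le|Dv_t|+Ce^{(a+C\varepsilon-\alpha'/4)t}\,.$$
Summing, we get $|Dv_t|\le Ce^{(a+C\varepsilon-\alpha'/4)t}$. Together with
(\ref{A1}), this shows that the increments are $O(\varepsilon e^{-\alpha't/8})$ in
$C^1(V_1)$. Apply the remark with $\alpha'$ in place of $\alpha$. The limit is the
required map $F$, and its H\"older exponent $\beta$ depends only on $\alpha$.\qed

\renewcommand{\theequation}{B\arabic{equation}}
\setcounter{equation}{0}
\section*{Appendix B: The Derivative of the Doubling Operator.}

{\bf Proof of Lemma B.1.} Write $s=s_1$, $\varepsilon=s_2$ and $\cD=\cD_2\cD_1$. All
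estimates are uniform on $\cP$ as $n\to\infty$. Recall that $\varepsilon$ is smaller
than any power of $s$. Put $a_j=\varphi_j(1)$ and $\chi_j=g_j''(1)/\Lambda_j$. Since
$\varphi_j''(1)=\Re\big(\mu(\mu-1)A_j\big)$, Lemma \ref{family} gives
$$a_j\to-1\,,\qquad G_1'(a_1)=1+O(\varepsilon)\,,\qquad
\chi_1\to-\frac{\omega^2+1-L}{L}\,,\qquad\chi_2\to-\omega^2\,.$$
Differentiating the formula for $\cR_j$, we find that
$(\cD_jh)(u)=B(\sigma_ju)/s_j$, where
$$B(v)=h\big(\varphi_j(G_j(v))\big)+g_j'\big(G_j(v)\big)\,h(v)\,.$$
This function is holomorphic and $O(\|h\|)$ on $|v|\le v_0$. Taylor expansion gives
\begin{equation}\label{B1}
\cD_jh=\frac{p_j(h)}{s_j}+k_j(h)\,u+O(s_j\|h\|)\,,
\end{equation}
where $p_j$ and $k_j$ are the uniformly bounded functionals
$$p_j(h)=h(a_j)+\Lambda_jh(0)\,,\qquad
k_j(h)=\frac{h'(a_j)}{G_j'(a_j)}+\chi_jh(0)+h'(0)\,.$$
The remainder in (\ref{B1}) consists of the terms of degree at least two. The terms
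of degree at least three add up to $O(s_j^2\|h\|)$.\medskip

\emph{Coordinates.} For $h\in\B$ put
$$h_0=h(0)\,,\qquad h_1=p_1(h)/s\,,\qquad h_2=h''(0)/(2\varepsilon)\,,$$
and let $h_3\in\B$ be the sum of the terms of $h$ of degree at least three. Then
$$h=h_0f_0+h_1f_1+h_2f_2+h^\sharp\,,$$
where
$$f_0=1-\frac{1+\Lambda_1}{a_1}\,u\,,\qquad f_1=\frac{s}{a_1}\,u\,,\qquad
f_2=\varepsilon\,(u^2-a_1u)\,,\qquad h^\sharp=h_3-\frac{h_3(a_1)}{a_1}\,u\,.$$
Note that $p_1$ vanishes on $f_0$, $f_2$ and $h^\sharp$. We will use the equivalent
norm
$$\|h\|_*=|h_0|+|h_1|+|h_2|+\|h_3\|/(\varepsilon s^2)\,.$$

Let $y_i=\cD_1f_i$. Direct substitution gives
\begin{gather*}
k_1(f_0)\to2(1-L)-\frac{\omega^2+1-L}{L}=-J\,,\qquad k_1(f_1)=-(2+o(1))\,s\,,\\
k_1(u^2-a_1u)=a_1\Big(\frac1{G_1'(a_1)}-1\Big)=O(\varepsilon)\,.
\end{gather*}
(The last equation is the sense in which the quadratic term acts like a change of
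slope.) Hence by (\ref{B1})
\begin{equation}\label{B2}
y_0=k_1(f_0)\,u+O(s)\,,\qquad y_1=1-(2+o(1))\,s\,u+O(s^2)\,,\qquad
y_2=O(\varepsilon s)\,.
\end{equation}
Since $p_2(1)=1+\Lambda_2=\xi s$ and $p_2(u)=a_2$, it follows that
\begin{equation}\label{B3}
p_2(y_0)=a_2k_1(f_0)+O(s)\to J\,,\qquad p_2(y_1)/s\to\xi+2\,.
\end{equation}
For any $h$, with $y=\cD_1h$, formula (\ref{B1}) with $j=2$ gives
\begin{equation}\label{B4}
\begin{aligned}
(\cD h)_0&=p_2(y)/\varepsilon\,,\qquad&
s\,(\cD h)_1&=(1+\Lambda_1)(\cD h)_0+a_1k_2(y)+O(\varepsilon\|y\|)\,,\\
(\cD h)_2&=O(\|y\|)\,,&(\cD h)_3&=O(\varepsilon^2\|y\|)\,.
\end{aligned}
\end{equation}

\emph{The two conditions.} Define
$$b_0=-\frac{a_1k_2(y_1)}{1+\Lambda_1}\,,\qquad b_2=(\cD f_1)_2\,,\qquad
c=(\cD f_2)_1\,.$$
By (\ref{B2}) and (\ref{B4}), the numbers $b_2$ and $c$ are bounded, while
$b_0\to-\omega^2/(1-L)\ne0$. Now set
$$I_1=\frac{\varepsilon}{1+\Lambda_1}\,(\cD f_1)_1\,,\qquad
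I_2=\frac{\varepsilon s}{1+\Lambda_1}\Big((\cD f_0)_1+\frac{c\,b_2}{b_0}\Big)\,.$$
These are continuous functions on $\cP$. By (\ref{B4}),
$$I_1=p_2(y_1)/s+O(\varepsilon/s)\,,\qquad I_2=p_2(y_0)+O(\varepsilon)\,,$$
so (\ref{B3}) shows that they have the stated limits.\medskip

\emph{The spectrum.} Suppose that $I_1=I_2=0$. We compute $\cD$ up to errors which
are $o(1)$ in the norm $\|\ \|_*$. The last coordinate is always negligible, since
by (\ref{B4}) it contributes $O(\varepsilon\|y\|/s^2)$.
\begin{itemize}
\item Since $I_2=0$, we have $(\cD f_0)_1=-cb_2/b_0$ and $p_2(y_0)=O(\varepsilon)$.
Then (\ref{B3}) gives $k_1(f_0)=O(s)$, so that $y_0=O(s)$. By the second and third
formulas of (\ref{B4}), both $(\cD f_0)_0$ and $(\cD f_0)_2$ are $O(s)$.
\item Since $I_1=0$, we have $(\cD f_1)_1=0$. By the second formula of (\ref{B4}),
$(\cD f_1)_0=b_0+O(\varepsilon)$.
\item Since $y_2=O(\varepsilon s)$, both $(\cD f_2)_0$ and $(\cD f_2)_2$ are $O(s)$.
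\item If $\|h\|_*\le1$, then $h^\sharp=O(\varepsilon s^2)$. Since $p_1(h^\sharp)=0$,
we also have $\cD_1h^\sharp=O(\varepsilon s^2)$. Hence $\|\cD h^\sharp\|_*=O(s)$.
\end{itemize}
Thus $\|\cD-N\|_*\to0$, where $N$ is the operator defined by
$$Nf_0=-\frac{c\,b_2}{b_0}\,f_1\,,\qquad Nf_1=b_0f_0+b_2f_2\,,\qquad Nf_2=c\,f_1\,,
\qquad Nh^\sharp=0\,.$$
The norm $\|N\|_*$ is bounded independently of $n$. Furthermore
$N^2f_1=(-cb_2+cb_2)f_1=0$, and therefore $N^3=0$. It follows that
$\|\cD^3\|_*\to0$. So the spectral radius of $\cD$ is less than one for large
$n$.\qed

\end{document}
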